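# The triangulation complexity of 3-manifolds, up to a universal constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Matveev complexity of every closed orientable 3-manifold up to a universal multiplicative constant, by an explicit formula in its geometric decomposition. For a hyperbolic manifold, the formula is the volume plus a continued-fraction term for each short geodesic. For graph manifolds, it shows that the upper bound of Cattabriga and Mulazzani is sharp up to a universal factor. The lower bound uses ρ-invariants of representations into finite von Neumann algebras. We construct these representations by proving a Dehn filling theorem for traces.

## 1. Introduction

Let $\Delta(M)$ be the least number of tetrahedra in a triangulation of a compact 3-manifold $M$, with self-identifications allowed. For closed orientable irreducible $M\ne S^3,\mathbb{RP}^3,L(3,1)$, it equals the Matveev complexity $c(M)$, which is additive under connected sum [Ma].

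Upper bounds come from constructions. Martelli and Petronio [MP] gave one for closed Seifert spaces. Cattabriga and Mulazzani [CM] gave one for closed graph manifolds and conjectured that it is sharp. Lower bounds are much harder. The main previous results are as follows.

- For hyperbolic manifolds, $\Delta\ge \mathrm{vol}/v_3$ (Gromov and Thurston [Th]). The ratio $\Delta/\mathrm{vol}$ is unbounded.
- Exact values are known for some special families, such as $L(2n,1)$ [JRT] and $L(3n,1)$ [HS]. For some families of even Dehn fillings, $\Delta$ is known up to an additive constant [JRST].
- Cha [C1, C2] bounded $L^2$ ρ-invariants linearly in $\Delta$. This gives the growth rate for $L(n,1)$ and for integer surgeries on a fixed knot.
- Lackenby and Purcell determined $\Delta$ up to a universal factor for elliptic manifolds and Sol torus bundles [LP2]. They did so for closed fibred hyperbolic manifolds up to a factor depending on the genus of the fibre [LP1].
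- Jackson [J] determined $\Delta$ up to a universal factor for Seifert spaces with non-empty boundary.

To my knowledge, no such two-sided estimate was known for general closed Seifert spaces, graph manifolds or hyperbolic manifolds. We prove one that covers all of these.

### The formula

A *marking* of a torus is a triple of slopes meeting pairwise once. Equivalently, it is a one-vertex triangulation, or a triangle of the Farey tessellation of $\mathbb H^2$. Markings are the vertices of the Farey tree, whose edges are flips. We identify a slope with the line of markings containing it, and write $d$ for the distance between subsets of the tree.

Let $S(p/q)$ be the sum of the partial quotients of $p/q$. If $(u,v)$ is a basis and $0<q<p$ are coprime, then $d(u,pv+qu)=S(p/q)-1$.

A flat torus has a *short marking*, formed by the sides of a non-obtuse fundamental lattice triangle. This is the Farey triangle containing its modulus. Ties are broken arbitrarily.

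Let $M$ be a compact connected orientable irreducible 3-manifold whose boundary is empty or consists of incompressible tori. Assume that $\pi_1M$ is infinite and that $M$ is not a Sol torus bundle. By geometrization, each JSJ piece is hyperbolic or Seifert fibred. Fix a fibration on each Seifert piece. For the twisted $I$-bundle over the Klein bottle, use the fibration over the disc with two cone points.

- For a primitive closed geodesic $\gamma$ of complex length $\ell+i\theta$ in a hyperbolic piece, let $\operatorname{dep}(\gamma)$ be the number of Farey edges crossed by the vertical ray from $(\theta+i\ell)/2\pi$ to $\infty$. It vanishes if $\ell>\pi$.
- Each side of a JSJ torus $T$ has a *datum*: the fibre slope on a Seifert side, and the short marking of the cusp on a hyperbolic side. Let $d_T$ be the distance between the two data.
- For a Seifert piece $N$, let $\Sigma_N$ be the base with its cone points deleted. Let $(p_i,q_i)$, with $0<q_i<p_i$, be the singular fibres. Fill each boundary torus along a slope that belongs to the datum on the other side and is not the fibre of $N$. Let $e(N)$ be the rational Euler number of the result. If $N$ meets $\partial M$, put $e(N)=0$ instead.

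Define
$$\Phi(M)=\sum_{N\ \rm hyperbolic}\Big(\operatorname{vol}N+\sum_{\gamma\subset N}\operatorname{dep}\gamma\Big)+\sum_{N\ \rm Seifert}\Big(1+|\chi(\Sigma_N)|+\sum_iS(p_i/q_i)+|e(N)|\Big)+\sum_Td_T .$$
The choices made above affect $\Phi$ by at most a bounded factor.

**Theorem A.** *There is a universal constant $C$ such that every $M$ as above satisfies*
$$C^{-1}\Phi(M)\le\Delta(M)\le C\,\Phi(M).$$

The closed orientable prime manifolds excluded here are $S^2\times S^1$ and those treated in [LP2]. By additivity, $c(M)$ is therefore determined up to a universal factor for **every closed orientable 3-manifold**.

Throughout, $O(\cdot)$ and $\asymp$ involve only universal constants.

**Corollary B.**

1. *If $M$ is orientable and hyperbolic of finite volume, then $\Delta(M)\asymp\operatorname{vol}M+\sum_\gamma\operatorname{dep}\gamma$.*
2. *If $M$ is a closed orientable aspherical Seifert space, then $\Delta(M)\asymp 1+|\chi(\Sigma_M)|+\sum S(p_i/q_i)+|e(M)|$.*
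3. *The upper bound $U(M)$ of [CM, Theorem 3] satisfies $c(M)\asymp U(M)$ for every graph manifold to which it applies.*

Part 3 is the conjecture of [CM] up to a universal factor. The exact conjecture remains open, and we do not estimate the constants.

### The method

We cut $M$ along tori into blocks of controlled total size. Up to a controlled error, a ρ-invariant of $M$ is a sum of contributions from these tori. The difficulty is cancellation, both between different tori and within a single continued fraction. We overcome it by prescribing the representation almost freely on each torus, using the following theorem.

A *trace* on a group is a positive-definite class function $\varphi$ with $\varphi(1)=1$.

**Theorem C (Dehn filling for traces).** *Take a finite-volume orientable hyperbolic 3-manifold or 2-orbifold. Remove horospherical neighbourhoods of all cusps and, in dimension 3, finitely many embedded tubes of radius at least $1$ about closed geodesics, all with disjoint closures. Let $G$ be the orbifold fundamental group of what remains.*

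*For each boundary component $T$, let $\varphi_T$ be a trace on $\pi_1T$ that vanishes on all nontrivial elements of Euclidean length at most $50$. Then there is a trace on $G$ that restricts to every $\varphi_T$ and vanishes on all nontrivial elliptic elements.*

When each $\varphi_T$ is the indicator function of a subgroup, this is the peripheral injectivity statement of group-theoretic Dehn filling [O, FM]. We need traces that do not come from quotient groups.

## 2. ρ-invariants of tracial representations

A *tracial algebra* is a von Neumann algebra $Q$ with a faithful normal tracial state $\operatorname{tr}$. Embeddings are unital and preserve the trace. A *representation* is a homomorphism $\alpha:G\to U(Q)$. On a manifold, we regard it as a flat bundle. By the GNS construction, the traces on $G$ are exactly the functions $\operatorname{tr}\circ\,\alpha$.

We use the following standard facts.

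- Finitely many tracial algebras embed in a common II$_1$ factor. In such a factor, two representations of a finite abelian group with the same trace are conjugate.
- Tracial amalgamated free products and HNN extensions exist [U, FV]. In particular, two embeddings of a tracial algebra in $Q$ become unitarily conjugate after enlarging $Q$.

Let $W$ be a compact oriented PL 4-manifold with a flat bundle $\alpha$. The algebra $\mathcal U$ of operators affiliated with $Q$ is von Neumann regular, so $H_2(W;\mathcal U)$ is finitely generated projective. The spectral theorem splits its intersection form into positive, negative and null parts. The signature $\sigma(W,\alpha)\in\mathbb R$ is the difference of the dimensions of the first two.

This signature satisfies Novikov additivity and bordism invariance. It is unchanged by enlarging $Q$ and is affine under weighted direct sums. Its absolute value is at most the dimension of $H_2(W;\mathcal U)/\operatorname{im}H_2(\partial W;\mathcal U)$. See [COT, §5] and [LS] for group von Neumann algebras. The proofs use only duality, regularity, the dimension function and the spectral theorem, so they apply to every $Q$.

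We adapt the approach of Chang–Weinberger [CW] and Cha [C1] to this setting. For a group $G$, put
$$G^+=\langle\, G\times G,\ u\mid u(1,g)u^{-1}=(g,g)\text{ for all }g\,\rangle,$$
and embed $G$ as $G\times1$. Let $A(G)$ be the union of $G\subset G^+\subset G^{++}\subset\cdots$. This construction is functorial, and $A(G)$ is acyclic by a theorem of Berrick [Be]. Hence $BA(G)$ has the oriented bordism groups of a point.

**Lemma 2.1.** *Every representation of $G$ extends to $A(G)$ after enlarging $Q$.*

*Proof.* Let $\lambda$ be the regular representation in the group von Neumann algebra $L(G)$. Represent $(g,h)$ by $\alpha(g)\otimes\lambda(h)$. The representations $1\otimes\lambda$ and $\alpha\otimes\lambda$ both have trace $\delta_1$, so both extend to embeddings of $L(G)$. Send $u$ to a unitary conjugating the first embedding to the second in a larger algebra. Iterate, and take the inductive limit. ∎

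If $W$ is closed, it is bordant over $A(\pi_1W)$ to a manifold with a constant map. Hence $\sigma(W,\alpha)=\sigma(W)$.

Similarly, a closed oriented 3-manifold $Y$ with a flat bundle $\alpha$ bounds some $(W,\alpha)$ after enlarging $Q$. Define
$$\rho(Y,\alpha)=\sigma(W,\alpha)-\sigma(W).$$
Two choices glue to a closed 4-manifold, with coefficients in the amalgamated product of the two enlargements over $Q$. So $\rho$ is well defined.

The invariant $\rho$ is affine under weighted direct sums, because a single $W$ over $A(\pi_1Y)$ serves for all $\alpha$. For a character of finite order, a multiple of $Y$ bounds over a finite cyclic group. In that case $\rho$ is therefore the invariant of [APS], up to sign convention.

**Proposition 2.2.** *For all $Y$, $Q$ and $\alpha$, we have $\rho(Y,\alpha)=O(\Delta(Y))$.*

*Proof.* Let $D^k$ be the standard simplex. Let $\Gamma_k$ be the group generated by $g_{ij}$, $0\le i<j\le k$, with relations $g_{ij}g_{jl}=g_{il}$. Using nerves as classifying spaces, we have tautological maps $D^k\to B\Gamma_k\to BA(\Gamma_k)$, compatible with inclusions of faces.

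For $k\le3$ we choose, once and for all, a triangulated oriented $(k+1)$-manifold $W_k\to BA(\Gamma_k)$ to play the role of $D^k\times I$. For an ordered simplicial complex $K$, let $W(K)$ be obtained from $K\times I$ by replacing the prism over each $j$-simplex with $W_j$.

Start with $W_0=I$ and the constant map. Given $W_0,\dots,W_{k-1}$, consider the closed oriented $k$-manifold
$$W(\partial D^k)\cup (D^k\times\{0,1\}).$$
Map it to $BA(\Gamma_k)$ by functoriality on $W(\partial D^k)$, tautologically on $D^k\times0$, and constantly on $D^k\times1$. Since $\Omega_k=0$ for $k=1,2,3$, it bounds over $BA(\Gamma_k)$. Let $W_k$ be a null-bordism. By induction and collaring, $W(K)$ is locally homeomorphic to $K\times I$, stratum by stratum. So it is an oriented manifold whenever $K$ is, which justifies the inductive step.

Now let $K$ be the second barycentric subdivision of a minimal triangulation of $Y$. Represent the flat bundle by a simplicial cocycle with values in a group $G\subset U(Q)$. This gives compatible homomorphisms $\Gamma_k\to G$, one for each simplex, and hence a map $W(K)\to BA(G)$.

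By Lemma 2.1, $W(K)$ is a bordism from $(Y,\alpha)$ to $Y$ with the trivial bundle, whose ρ-invariant is zero. It has $O(\Delta(Y))$ simplices, so both of its signatures are $O(\Delta(Y))$. ∎

The next lemma is a weak form of Wall's non-additivity theorem.

**Lemma 2.3.** *Let $X_1,X_2,X_3$ be oriented 3-manifolds with common boundary $\mathcal T$, a union of $n$ tori. Suppose they carry flat bundles that agree on $\mathcal T$. Then*
$$|\rho(X_1\cup-X_2)+\rho(X_2\cup-X_3)+\rho(X_3\cup-X_1)|\le 8n.$$

*Proof.* Attach the manifolds $X_i\times I$ to $\mathcal T\times(\text{hexagon})$ along alternate sides. The result $W$ is bounded by the three closed manifolds. With twisted or trivial coefficients, $H_2(W,\bigsqcup X_i)\cong H_1(\mathcal T)^2$ has dimension at most $4n$. Each $X_i$ lies in $\partial W$, so both signatures have absolute value at most $4n$. ∎

## 3. Proof of Theorem C

We cone off the boundary as in [FM]. We then define an inner product on $\mathbb C[G]$ using geodesics, in the way that reduced words are used for free products of states. The main point is that this inner product does not depend on the base points.

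### Coning off

Near a boundary component $T=\{r=R\}$, the metric is $dr^2+\sum h_i(r)^2dx_i^2$, where each $h_i$ is $e^r$, $\sinh r$ or $\cosh r$. We have $h_i'(R)/h_i(R)\ge\tanh1>1/2$. So we can continue $h_i$ over $[R-2,R]$ as a smooth convex increasing function that equals $h_i(R)(r-R+2)/4$ near $R-2$.

The resulting metric is nonpositively curved. Near $r=R-2$, it is the Euclidean cone on $T$ scaled by $1/4$.

The group $P_T=\pi_1T$ injects into $G$. Indeed, only powers of a tube meridian die in the original manifold, and these link the axis in $\mathbb H^3$.

Let $X$ be the metric completion of the orbifold universal cover. Call the added points *apexes*. The link of an apex is a Euclidean line or plane, on which its stabilizer, a conjugate of $P_T$, acts freely by translations. The space $X$ is complete, simply connected and locally CAT(0), hence CAT(0) [BH, II.3.14 and II.4.1].

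For the rest of this section, lengths in $P_T\otimes\mathbb R$ are measured in the link. Thus $\varphi_T(v)=0$ for $0<|v|\le12$.

### Broken paths

Call a point *generic* if it has trivial stabilizer. The generic points form a connected open set containing no apex. Fix generic points $x,y$.

A *segment* is a geodesic with no apex in its interior. A *broken path* is a concatenation $s_0\cdots s_k$ of nonconstant segments meeting at apexes. We also allow a constant path at a generic point, counted as a single segment. We consider broken paths from $Gx$ to $Gy$, up to the action of $G$. The *class* of a path from $x$ to $gy$ is $g$. Its *type* is the sequence of $G$-orbits of its segments.

At each apex on the path, the *turn* is the vector in $P_T\otimes\mathbb R$ from the entry point to the exit point in the link. A broken path is geodesic exactly when all its turns have length at least $\pi$.

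For consecutive segment orbits $s,s'$, the possible turns form a coset $D(s,s')$ of $P_T$. The broken paths of a given type correspond bijectively to $\prod_iD(s_{i-1},s_i)$.

There are only finitely many types of bounded length. To see this, delete small balls about the apexes, leaving a proper cocompact $G$-space. A segment of bounded length meets boundedly many of the balls. Each passage through a ball subtends an angle less than $\pi$, so it can be replaced by a path of bounded length on the boundary of the ball. Hence, modulo $G$, there are finitely many possibilities for the pair of endpoints. A broken path of bounded length has boundedly many segments, so the claim follows.

### The inner product

Give $\mathbb C[D(s,s')]$ the positive semidefinite form $\langle w,w'\rangle=\varphi_T(w-w')$. The turns of length at most $6$ are orthonormal.

For $r\in\{\pi,5\}$, let $K_r(s,s')$ be the orthogonal complement of the turns of length less than $r$. It has the basis
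$$w-\sum_{|v|<r}\langle w,v\rangle v\qquad(|w|\ge r).$$
Sending each broken path to its class defines a linear map
$$\Theta:\bigoplus_{\text{types}}\ \bigotimes_{i=1}^kK_\pi(s_{i-1},s_i)\longrightarrow\mathbb C[G].$$
An empty tensor product is $\mathbb C$ with its usual form.

The product basis of the domain is indexed by geodesics, and hence by $G$. The basis vector indexed by $g$ maps to $g$ plus a combination of classes $h$ of non-geodesic paths of the same length. These satisfy $d_X(x,hy)<d_X(x,gy)$. Only finitely many such distances lie below any bound, so $\Theta$ is an isomorphism by induction on distance.

Transport the orthogonal sum of the tensor product forms to $\mathbb C[G]$. We obtain a positive semidefinite form $\langle\,,\rangle_{x,y}$.

**Lemma 3.1.** *This form does not depend on $x$ or $y$.*

*Proof.* We show that it is locally constant in $y$. The argument for $x$ is symmetric.

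Take $y'$ so close to $y$ that, for every apex $Y$ and every $g$, the directions of $[Y,gy]$ and $[Y,gy']$ are at distance less than $1$ in the link. This is possible by CAT(0) comparison, since $y$ has positive distance from the set of apexes.

A *tail* is a geodesic $t$ from an apex or a point of $Gx$ to a point $gy$, all of whose turns have length less than $5$. Let $t'$ be the geodesic from the same starting point to $gy'$.

All turns of $t'$ have length less than $6$. Otherwise, follow $t'$ to an apex where it turns by at least $6$, and continue along the geodesic to $gy$. This path turns by more than $5$ there. So it is geodesic and equals $t$, a contradiction.

We have the orthogonal splitting $K_\pi=\operatorname{span}\{w:\pi\le|w|<5\}\oplus K_5$. Apply it at the last turn and work backwards, stopping at the first factor $K_5$. This writes $\mathbb C[G]$ as a $\langle\,,\rangle_{x,y}$-orthogonal direct sum of subspaces of two kinds:

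- the line spanned by the class of a tail starting at $x$;
- for a tail $t$ starting at an apex, the image of
$$K_\pi(s_0,s_1)\otimes\dots\otimes K_\pi(s_{j-1},s_j)\otimes K_5(s_j,t)\otimes t .$$

Here $K_5(s_j,t)$ refers to the first segment of $t$, and the last factor is the tensor product of the turns of $t$.

Replacing $t$ by $t'$ identifies $D(s_j,t)$ with $D(s_j,t')$ by a translation of length less than $1$. This preserves the form and the classes of broken paths. It carries $K_5(s_j,t)$ into $K_\pi(s_j,t')$. The turns of $t'$ are unit vectors in their spaces $K_\pi$. So each summand lies in a single type for $(x,y')$, and the two forms agree on it.

It remains to show that two distinct summands, with tails $t_1,t_2$, are orthogonal for $(x,y')$. We may assume they lie in the same type, and that $t_1'$ has no more segments than $t_2'$. If a turn of $t_1'$ differs from the corresponding turn of $t_2'$, these two turns are orthogonal and we are done.

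Otherwise $t_1'$ is a terminal part of $t_2'$. It is a proper part, since the summands are distinct. Thus $t_2'$ consists of a geodesic $a$ with last segment $s$, then a turn $w'$, then $t_1'$. At the position of $w'$, the first summand has the factor $K_5(s,t_1)$.

Let $w\in D(s,t_1)$ correspond to $w'$. If $|w|\ge5$, then $a,w,t_1$ is a geodesic with the same endpoints as $t_2$. This is impossible, because $t_2$ is a tail. So $|w|<5$, and $w$ is orthogonal to $K_5(s,t_1)$. ∎

By construction, $\langle agb^{-1},ahb^{-1}\rangle_{ax,by}=\langle g,h\rangle_{x,y}$. By Lemma 3.1, the form is therefore invariant under left and right multiplication. So $\varphi(g)=\langle g,1\rangle$ is a positive-definite class function.

To compute it, take $x=y$. Then $\varphi(g)$ is the coefficient of the constant path in $\Theta^{-1}(g)$. In particular $\varphi(1)=1$, and $\varphi(g)=0$ whenever $[x,gx]$ is a nonconstant segment. Taking $x$ near a fixed point shows that $\varphi$ vanishes on nontrivial elliptic elements.

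Finally, take $x$ near the apex fixed by $P_T$, and let $s$ be the radial segment from $x$ to the apex. Then $D(s,\bar s)=P_T$, and the path with turn $v$ has class $v$. Write
$$v=k+\sum_{|w|<\pi}\varphi_T(v-w)\,w,\qquad k\in K_\pi(s,\bar s).$$
For $0<|w|<\pi$, the geodesic $[x,wx]$ is a nonconstant segment. So only $w=0$ contributes to the constant path, and $\varphi(v)=\varphi_T(v)$. This proves Theorem C. ∎

## 4. An estimate for lens spaces

Let $0<q<p$ be coprime. For a suitable identification $\pi_1L(p,q)=\mathbb Z/p$ and every character $\xi$, [APS, Proposition 2.12] gives
$$\rho(L(p,q),\xi)=\pm\sum_{k\ne0}\kappa_k(\xi(k)-1),\qquad \kappa_k=\frac1p\cot\frac{\pi k}p\cot\frac{\pi kq}p. \tag{1}$$
The sign depends only on the orientation.

**Lemma 4.1.** *For every $b$ there is a constant $C_b$ with the following property. If $0\in B\subset\mathbb Z/p$ and $|B|\le b$, then the function $F_B(\xi)=\sum_{k\notin B}\kappa_k\xi(k)$ satisfies*
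$$\max_\xi|F_B(\xi)|\ge S(p/q)/C_b-C_b.$$

*Proof.* Write $\|\cdot\|$ for distance to $\mathbb Z$. We use $|\cot\pi x|\le1/(\pi\|x\|)$, and $|\cot\pi x|\ge1/(4\|x\|)$ when $\|x\|\le1/4$.

First consider $F=F_{\{0\}}$. We use a Riesz product, as in Halász's method in discrepancy theory [H]. Let $q/p=[0;a_1,\dots,a_n]$ have convergents $r_i/n_i$, and put $\delta_i=|n_iq/p-r_i|$. Then
$$\frac1{2n_{i+1}}\le\delta_i\le\frac1{n_{i+1}},\qquad n_{i+2}\ge2n_i,\qquad\delta_{i+2}\le\delta_i/2 .$$
Among the indices $0\le i<n$, discard those with $n_i>p/4$ or $\delta_i>1/4$. There are $O(1)$ of them, and each has $a_{i+1}<4$. The others satisfy
$$|\kappa_{n_i}|\ge\frac1{16n_i\delta_i}\ge \frac{a_{i+1}}{16}.$$
Among these, choose a residue class $I$ modulo $4$ with $\sum_Ia_{i+1}\ge S(p/q)/4-O(1)$.

Let $k=\sum\pm n_l$ be a signed sum over a nonempty subset of $I$, with least index $i$ and greatest index $j=i+4g$. Then
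$$\tfrac23n_j\le|k|\le p/3,\qquad\|kq/p\|\ge\tfrac23\delta_i.$$
So $k\ne0$ modulo $p$. If $g\ge1$, then also
$$|\kappa_k|\le\frac{9}{4\pi^2n_j\delta_i}\le\frac{n_{i+1}}{2n_j}\le4^{-g}.$$

The function
$$R(\xi)=\prod_{i\in I}\Big(1+\tfrac1{16}\operatorname{sgn}(\kappa_{n_i})\operatorname{Re}\xi(n_i)\Big)$$
is therefore positive with mean $1$. Expanding the product, the mean of $FR$ is at least
$$\frac1{16}\sum_I|\kappa_{n_i}|-\frac{|I|}{16^2}\sum_{g\ge1}\Big(\frac{17}{16}\Big)^{g-1}4^{-g}\ \ge\ \frac1{512}\sum_Ia_{i+1}.$$
Hence $\max|F|\ge S(p/q)/2048-O(1)$.

For general $B$, choose $k$ maximizing $|\kappa_k|$, and call the maximum $A$. Then $\max|F|\le\max|F_B|+bA$. If $A<b$, we are done.

Suppose $A\ge b$, and put $x=\|k/p\|$ and $y=\|kq/p\|$. Since $x,y\ge1/p$ and $A\le1/(\pi^2pxy)$, we have $x,y\le1/(9b)$. So the elements $jk$, for $1\le j\le b+1$, are distinct and nonzero, and
$$|\kappa_{jk}|\ge\frac1{16pj^2xy}\ge \frac A{2j^2}.$$
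One of them lies outside $B$, and so gives a Fourier coefficient of $F_B$. Thus $A\le2(b+1)^2\max|F_B|$, and the lemma follows. ∎

## 5. Blocks, necks and the upper bound

Put
$$\Phi_0=\sum_{N\ \rm hyperbolic}\operatorname{vol}N+\sum_{N\ \rm Seifert}(1+|\chi(\Sigma_N)|).$$
Let $\varepsilon_0<1$ be a 3-dimensional Margulis constant, and put $\varepsilon_1=\varepsilon_0/10$. The cusps of a hyperbolic 2-orbifold have disjoint neighbourhoods bounded by horocycles of some universal length $\varepsilon_2\le1$. Put $L=50/\varepsilon_2$.

### Hyperbolic blocks

Let $\gamma$ have complex length $\ell+i\theta$. The torus of radius $R$ about $\gamma$ in $\mathbb H^3/\langle\gamma\rangle$ has lattice generated by the meridian $\mu=2\pi\sinh R$ and by $\theta\sinh R+i\ell\cosh R$. Choose $R$ so that its systole is $\varepsilon_1$. Its area $2\pi\ell\sinh R\cosh R$ is then at least $\frac{\sqrt3}2\varepsilon_1^2$.

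We can therefore fix a universal $\varepsilon<\varepsilon_1$ such that $\ell<\varepsilon$ implies $R\ge1$ and $|\mu|>L$. In that case the shortest slope is not the meridian, and it has length less than $\varepsilon_0$ out to radius $R+1$.

From a hyperbolic piece $N$, remove these tubes about all geodesics shorter than $\varepsilon$. Remove also the cusps, cut at systole $\varepsilon_1$. Call the result an *H-block*.

By the Margulis lemma, its boundary tori have disjoint embedded collars of width $1$. So their number and total area are $O(\operatorname{vol}N)$. The injectivity radius of $N$ on the block has a universal lower bound, since displacement increases as one leaves a tube or cusp.

If $a,b$ is a reduced basis for a boundary torus $T$, then $\operatorname{area}T\ge\frac{\sqrt3}2\varepsilon_1|b|$. Each slope $u$ of the short marking has length at most $2|b|$, so
$$\operatorname{area}(T)/|u|\ge\varepsilon_1/3. \tag{2}$$

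**Lemma 5.1.** *The H-block has a triangulation with $O(\operatorname{vol}N)$ tetrahedra that restricts to the short marking $\tau$ on each boundary torus. Moreover,*
$$\sum_{\gamma\subset N}\operatorname{dep}\gamma=\sum_{\rm tubes}d(\tau,\mu)+O(\operatorname{vol}N).$$

*Proof.* The block has uniformly bounded geometry, including along its flat boundary. The usual Jørgensen–Thurston construction (see [Th, §5.11] and [KR]) triangulates it with $O(\operatorname{vol}N)$ tetrahedra. We carry this out starting from a triangulation of the boundary by straight triangles of bounded shape, at a fixed small scale.

By (2), the straight short marking of $T$ has total length $O(\operatorname{area}T)$. So it has a common subdivision with the boundary triangulation that has $O(\operatorname{area}T)$ cells. A cell structure and a subdivision of it are joined by a triangulated $T\times I$ of linear size, obtained by coning the prisms. Attach two such collars to each boundary torus. This proves the first claim.

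For a tube, $d(\tau,\mu)$ is, up to $O(1)$, the number of Farey edges crossing the vertical ray above the modulus $z=(\theta+i\ell\coth R)/2\pi$. The point $(\theta+i\ell)/2\pi$ lies within hyperbolic distance $1$ of $z$. The representative of $z$ in the modular fundamental domain has height $\operatorname{area}(T)/\varepsilon_1^2$. So the unit ball about $z$ meets $O(\operatorname{area}T)$ Farey edges, and
$$\operatorname{dep}\gamma=d(\tau,\mu)+O(\operatorname{area}T).$$

Each primitive geodesic with $\varepsilon\le\ell\le\pi$ has bounded depth and meets the block. By the injectivity radius bound, there are $O(\operatorname{vol}N)$ such geodesics. ∎

### Seifert blocks and necks

From each Seifert piece $N$, remove neighbourhoods of the singular fibres and of one regular fibre. The resulting circle bundle is an *S-block*. We write $f$ for its fibre.

Thus $M$ is a union of H-blocks, S-blocks and solid tori, glued along $O(\Phi_0)$ tori that we call *necks*. The neck around the chosen regular fibre is the *Euler neck* of $N$.

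Each side of a neck has a datum: the short marking, the fibre $f$, or the meridian $\mu$. On every non-Euler neck $T$, choose markings $\tau,\tau'$ in the two data that realize the distance $d_T$ between them.

On a Seifert side, this marking has the form $\{f,s,s+f\}$. It is a nearest point of the line $f$ to the opposite datum. So every slope of that datum other than $f$ has the form $ps+qf$ with $|q/p|\le1$.

A section of an S-block can be prescribed on all but one boundary torus. Choose one whose boundary is $s$ on each non-Euler neck. On the Euler neck, write $s$ again for the boundary of the section, and write $\mu=s+b_Nf$. If $N$ meets $\partial M$, we can arrange that $b_N=0$. The formula for the Euler number gives
$$|b_N|=|e(N)|+O(1+|\chi(\Sigma_N)|).$$
On the Euler neck, take $\tau=\{f,s,s+f\}$ and a nearest marking $\tau'$ containing $\mu$. Their distance is $d_T=|b_N|+O(1)$.

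A neck around a singular fibre has $d_T=S(p_i/q_i)-1$. Together with Lemma 5.1, these estimates give
$$\Phi(M)\asymp\Phi_0+\sum_{\rm necks}d_T. \tag{3}$$

The blocks, including the solid tori, have triangulations that induce the chosen markings and use $O(\Phi_0)$ tetrahedra in total. For an S-block, subdivide the prisms over a triangulation of the section. For a solid torus, the marking contains the meridian, so $O(1)$ tetrahedra suffice.

Join the two markings at each neck by a triangulated $T\times I$ with $O(1+d_T)$ tetrahedra, layering one tetrahedron for each flip. By (3), $\Delta(M)=O(\Phi(M))$.

## 6. The lower bound

### 6.1. Reductions

If $M$ has boundary, its double $DM$ satisfies $\Delta(DM)=O(\Delta(M))$. We may ignore the $I$-bundles over the torus and the Klein bottle. In all other cases, each piece of $M$ either appears twice in $DM$ or is a Seifert piece that gets doubled. The data on the original JSJ tori are unchanged. So $\Phi(M)=O(\Phi(DM))$, and we may assume that $M$ is closed.

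Next suppose that some pieces are twisted $I$-bundles $K$ over Klein bottles. Let $\widetilde M$ be the double cover dual to the union of these Klein bottles. Each $K$ lifts to $T^2\times I$, and every other piece lifts to two copies.

The deck involution $\iota$ acts on $\pi_1\partial K$ with eigenslopes $f$ and $h$, the fibres of the two fibrations of $K$. It inverts the edge $E=f\cap h$ of the Farey tree. The datum $a$ on the other side of $\partial K$ is neither $f$ nor $h$, so it lies on one side of $E$. The corresponding torus of $\widetilde M$ has data $a$ and $\iota a$, at distance $2d(a,E)+1$.

Filling $K$ along $ph+qf$ gives Euler number $\pm q/p$. Hence $d_{\partial K}$ and $|e(K)|$ are both at most $d(a,E)+O(1)$. If $a$ is a fibre slope, then the lines $f$ and $\iota a$ project to the line $a$ within distance $1$ of the projection of $E$. So the Euler number of the neighbouring piece changes by $O(1)$ for each such torus.

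It follows that $\Phi(M)=O(\Phi(\widetilde M))$, unless $M$ is a union of two such $I$-bundles. In that case, let $E,E'$ be the two edges, so that $\Phi(M)=O(1+d(E,E'))$. Then $\widetilde M$ is a Sol torus bundle whose monodromy $\iota\iota'$ has translation length at least $2d(E,E')$ on the Farey tree. By [LP2], the complexity of a Sol torus bundle is comparable to this translation length. This settles that case, since $\Delta(\widetilde M)\le2\Delta(M)$.

We may now assume that $M$ is closed and that every Seifert piece has hyperbolic base orbifold, unless $M$ itself is Seifert fibred with Euclidean base. Put $t=\Delta(M)$. We claim that
$$\Phi_0=O(t). \tag{4}$$

The total hyperbolic volume is $v_3$ times the simplicial volume [So], and so is $O(t)$. A Euclidean base contributes $O(1)$.

For the other Seifert pieces, cut $\Sigma_N$ along two-sided curves into $|\chi(\Sigma_N)|$ pairs of pants and some Möbius bands. The vertical tori over these curves, together with the JSJ tori, are disjoint and incompressible. No complementary component is $T^2\times I$. By Kneser–Haken finiteness there are $O(t)$ such tori, and hence $O(t)$ complementary components. This proves (4).

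By (3), it remains to show that $\sum d_T=O(t)$.

### 6.2. A finite-index subgroup for each neck

Write $P_T=\pi_1T$ additively, and write $u\cdot v$ for the intersection number. Fix a universal integer $m>L/\varepsilon_1$. For each Seifert piece $N$, choose $m_N\in\{m,2m\}$. Call a neck *small* if it surrounds a fibre of multiplicity at most $L$. Euler necks are small.

Assign a slope and a multiplier to each side of a neck, as follows.

| Side | Slope | Multiplier | Protected elements of $P_T$ |
|---|---|---|---|
| solid torus | $\mu$ | $1$ | the multiples of $\mu$ |
| S-block of $N$ | $f$ | $m_N$ | those with $\lvert g\cdot f\rvert\le L$ |
| H-block | a slope of the short marking | $m$ | those of length at most $L$ |

Write $u,u'$ for the two slopes and $n,n'$ for the two multipliers. On an H-side with $d_T>0$, choose the slope removed by the first flip towards the other side. If $d_T=0$, make any choice with $u\ne u'$. On every non-Euler neck we then have $u\ne u'$ and $d(u,u')=d_T$.

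Put $\Lambda_T=\langle nu,n'u'\rangle$, with one exception described below. This subgroup contains $\mu$ if one side is a solid torus. We need two further properties.

**(S)** On an S-side, $\Lambda_T\cap\langle f\rangle=\langle m_Nf\rangle$. If $T$ is not small, no $g\in\Lambda_T$ has $0<|g\cdot f|\le L$.

**(H)** On an H-side, $\Lambda_T$ has no nonzero element of length at most $L$.

Property (S) holds because $g\cdot f$ is a multiple of $n'(u'\cdot f)$ when $u=f$.

If $T$ does not bound a tube, (H) holds because $\Lambda_T\subset mP_T$. For a tube, $\Lambda_T=\langle mu,\mu\rangle$. The nonzero multiples of $mu$ are longer than $L$. By (2), every other nonzero element is at distance at least $|u\cdot\mu|\,\varepsilon_1/3$ from the line $\mathbb Ru$. So (H) holds if $|u\cdot\mu|>3L/\varepsilon_1$.

The exception is a tube with $|u\cdot\mu|\le3L/\varepsilon_1$. We call its neck *shallow*, and note that $d_T=O(1)$. For such a neck, put $\Lambda_T=\langle\mu\rangle+kP_T$ instead. Since $|\mu|>L$, property (H) holds for all large $k$.

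An *admissible system* assigns to each neck a probability measure $\nu_T$ on the characters of $P_T$, subject to two conditions.

- The measure is supported on finitely many characters, all of finite order.
- The trace $\varphi_T(g)=\int\xi(g)\,d\nu_T(\xi)$ agrees with the indicator $1_{\Lambda_T}$ on the protected elements of both sides.

The *base system* is $\varphi_T=1_{\Lambda_T}$. It corresponds to the uniform measure on the characters of $P_T/\Lambda_T$. On a small neck, admissibility forces $\varphi_T=1_{\Lambda_T}$, because every element is congruent modulo $\mu$ to a protected one.

**Lemma 6.1.** *For every admissible system there is a representation $\alpha$ of $\pi_1M$ in a II$_1$ factor such that $\operatorname{tr}\circ\,\alpha$ restricts to $\varphi_T$ on each neck.*

*Proof.* Let $N'$ be the union of the S-block of $N$ with the solid tori bounded by its small necks. It suffices to find a suitable trace on each H-block, each $N'$ and each remaining solid torus. We can then realize all these traces in one II$_1$ factor. At each neck, the two representations of $P_T$ have finite image and the same trace. So they are conjugate, and the flat bundles can be glued.

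For a solid torus, $\varphi_T$ descends because $\varphi_T(\mu)=1$. For an H-block, use (H) and Theorem C. If $N'$ is closed, take the indicator function of the normal subgroup generated by $m_Nf$. This includes the case of a Euclidean base, where all multiplicities are at most $6$.

Suppose that $N'$ has boundary and orientable base. The base is a cusped hyperbolic orbifold with group $\pi_1N'/\langle f\rangle$. On each boundary torus, (S) shows that $\xi(f)$ is uniformly distributed over the $m_N$-th roots of unity. Conditioning $\nu_T$ on $\xi(f)=\omega$ gives the trace
$$\varphi_{T,\omega}(g)=\sum_{j\bmod m_N}\omega^{-j}\varphi_T(g+jf).$$
By (S), this vanishes when $0<|g\cdot f|\le L$.

The fibre has infinite order in $H_1(N')$, so there is a character $\tilde\omega$ of $\pi_1N'$ with $\tilde\omega(f)=\omega$. The functions $\tilde\omega^{-1}\varphi_{T,\omega}$ descend to traces on the cusp groups $P_T/\langle f\rangle$. By the choice of $L$, Theorem C extends them to a trace $\psi_\omega$ on the orbifold group.

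Pull $\psi_\omega$ back to $\pi_1N'$, and take the trace
$$\frac1{m_N}\sum_\omega\tilde\omega\,\psi_\omega.$$
It restricts to $\varphi_T$ on each boundary torus. Since $\psi_\omega$ vanishes on nontrivial elliptic elements, it restricts to $1_{\langle\mu,m_Nf\rangle}$ on each small neck.

If the base is non-orientable, apply this construction to the double cover with orientable base. Each neck has two homeomorphic lifts, and we prescribe $\varphi_T$ on both. Average the resulting trace with its conjugate under the deck transformation, and extend it by zero to $\pi_1N'$. ∎

### 6.3. Localizing ρ to the necks

Let $J$ be the product of a one-holed torus with a circle. Every character $\xi$ of $\pi_1\partial J$ of finite order $k$, regarded as a scalar representation in $U(k)$, extends to $\pi_1J$. To extend it, send the circle factor to its scalar, and send the two free generators to clock and shift matrices with the required scalar commutator.

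For a neck $T$, form a closed manifold $D_T$ by attaching a copy of $J$ to each end of $T\times I$. Match the two product slopes of $\partial J$ with two slopes of $\tau$ at one end, and with two slopes of $\tau'$ at the other.

For each finite-order character $\xi$ of $P_T$, fix an extension $\alpha_\xi$ to $D_T$ as above. Put $r_T(\xi)=\rho(D_T,\alpha_\xi)$. Proposition 2.2 gives
$$r_T(\xi)=O(1+d_T). \tag{5}$$

Suppose that $v,v'$ are distinct slopes within a universally bounded distance of $\tau,\tau'$, respectively. Let $L(v,v')$ be the lens space obtained by filling $T\times I$ along them. Then
$$r_T(\xi)=\rho(L(v,v'),\xi)+O(1)\qquad\text{whenever }\xi(v)=\xi(v')=1. \tag{6}$$
To see this, apply Lemma 2.3 to $T\times I$, the two copies of $J$, and the two solid tori. The copies of $J$ filled by the solid tori have bounded complexity, so Proposition 2.2 bounds their ρ-invariants.

**Proposition 6.2.** *Every admissible system satisfies*
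$$\sum_T\int r_T\,d\nu_T=O(t).$$

*Proof.* Take $\alpha:\pi_1M\to U(Q)$ from Lemma 6.1. On a neck, $\alpha=\sum_\xi\xi\,p_\xi$, where the $p_\xi$ are orthogonal projections of trace $\nu_T(\{\xi\})$. Embed the matrix algebra of $\alpha_\xi$ unitally in $p_\xi Qp_\xi$. This extends $\alpha|_{T\times I}$ over $D_T$, with ρ-invariant $\int r_T\,d\nu_T$.

Apply Lemma 2.3 to the disjoint union of the blocks, the union of the thickened necks, and the union of the copies of $J$. The three closed manifolds are $M$, the union of the $D_T$, and the union of the blocks capped off by copies of $J$. The last has a triangulation with $O(\Phi_0)$ tetrahedra, by Section 5. Hence
$$\rho(M,\alpha)=\sum_T\int r_T\,d\nu_T+O(\Phi_0).$$
Now use Proposition 2.2 and (4). ∎

### 6.4. The non-Euler necks

Take every $m_N=m$. Let $T$ be a neck that is neither small nor shallow, with $p=|u\cdot u'|\ge2$. All other non-Euler necks have $d_T=O(1)$.

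Put $Z=P_T/\langle u,u'\rangle=\pi_1L(u,u')$, a cyclic group of order $p$. Let $B\subset Z$ be the image of the protected elements. It is symmetric and contains $0$.

Its size is at most a universal constant $b$. Indeed, an H-side protects boundedly many elements, since its systole is $\varepsilon_1$. An S-side contributes at most $2L+1$ elements, since $f$ dies in $Z$. A solid torus contributes only $0$.

Choose a character $\xi$ of $Z$ that maximizes $|F_B|$ for the lens space $L(u,u')$. On the characters $\psi$ of $Z$, define the real signed measure
$$\eta_T=\delta_\xi-\frac1p\sum_\psi\Big(\sum_{k\in B}\xi(k)\overline{\psi(k)}\Big)\delta_\psi .$$
Its Fourier transform is zero on $B$ and equals $\xi$ off $B$. Its total variation is at most $1+b$, and each of its point masses is at least $-b/p$.

The base measure gives each $\psi$ mass $1/(nn'p)\ge1/(m^2p)$. So adding $\eta_T/(m^2b)$ to the base measure gives another probability measure, with the same values of $\varphi_T$ on protected elements. We can make this change at any set of these necks, and the system remains admissible.

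By (1) and (6), the resulting change in $\int r_T\,d\nu_T$ is
$$x_T=\pm\frac{F_B(\xi)}{m^2b}+O(1).$$
Since $d(u,u')=d_T$, Lemma 4.1 gives $d_T=O(1+|x_T|)$.

Apply Proposition 6.2 to three systems: the base system, the system changed exactly where $x_T>0$, and the system changed exactly where $x_T<0$. Subtracting gives $\sum|x_T|=O(t)$. There are $O(t)$ necks, so
$$\sum_{T\text{ non-Euler}}d_T=O(t). \tag{7}$$

### 6.5. The Euler necks

Let $T$ be the Euler neck of $N$. Let $A_N(n)$ be the mean of $r_T$ over the characters with $\xi(\mu)=\xi(f)^n=1$. Apply Proposition 6.2 to the base system for an arbitrary choice of the $m_N$. By (5) and (7), the non-Euler necks contribute $O(t)$. Hence
$$\sum_NA_N(m_N)=O(t).$$
Choose each $m_N$ first to maximize $A_N$, and then to minimize it. Subtracting gives
$$\sum_N|A_N(m)-A_N(2m)|=O(t). \tag{8}$$

Write $b_N=b'+b''$, where $2m\mid b'$ and $|b''|<2m$. We may assume that $p=|b'|\ge4m$, since otherwise $d_T=O(1)$.

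The slope $v=s+b''f=\mu-b'f$ is within bounded distance of $\tau$. All the characters in the two averages are trivial on $v$ and $\mu$. The lens space $L(v,\mu)$ is $L(p,1)$ up to orientation, so its coefficients $\kappa_k=p^{-1}\cot^2(\pi k/p)$ are nonnegative.

For $n\mid p$, the mean of $\xi(k)$ over the characters with $\xi^n=1$ is $1$ if $n\mid k$, and $0$ otherwise. So (1) and (6) give
$$|A_N(m)-A_N(2m)|=\sum_{m\mid k,\ 2m\nmid k}\kappa_k+O(1)\ \ge\ \kappa_m-O(1)\ \ge\ \frac p{16m^2}-O(1).$$
By (8), $\sum_N|b_N|=O(t)$.

Together with (3), (4) and (7), this gives $\Phi(M)=O(\Delta(M))$ and completes the proof of Theorem A. ∎

## 7. Proof of Corollary B

Parts 1 and 2 are special cases of Theorem A.

For part 3, the Seifert pieces $N$ in [CM] are the JSJ pieces. Write $\hat b_N$ for their integer parameters, and $\left(\begin{smallmatrix}\alpha_j&\beta_j\\ \gamma_j&\delta_j\end{smallmatrix}\right)$ for the normalized gluing matrices. The terms of $U(M)$ that count edges, handles, boundary components and singular fibres total $O(\Phi_0)$. The correction term for $N$ is at most $|\hat b_N|+O(1+|\chi(\Sigma_N)|)$. Hence
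$$U(M)\le O(\Phi_0)+\sum S(p_i/q_i)+\sum_{|\beta_j|>1}S(\beta_j/\delta_j)+\sum_N|\hat b_N|.$$

In the coordinates of [CM], the fibre of the neighbouring piece is $(\beta_j,\delta_j)$ on one side of the $j$-th torus $T_j$, and $(\beta_j,-\alpha_j)$ on the other. Normalization gives $0\le\alpha_j/\beta_j<1$ and $0\le\delta_j/\beta_j<1$. Thus $S(\beta_j/\delta_j)=d_{T_j}+1$ when $|\beta_j|>1$, and
$$|\hat b_N|\le|e(N)|+O(1+|\chi(\Sigma_N)|).$$
So $U(M)=O(\Phi(M))=O(c(M))$ by Theorem A. The inequality $c(M)\le U(M)$ is [CM, Theorem 3]. ∎
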